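\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Local rigidity without higher rank]{Local rigidity of algebraic actions\\ without higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

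\begin{abstract}
We prove $C^\infty$ local rigidity for partially hyperbolic algebraic actions of rank one groups and their lattices. Every affine action of a lattice in $Sp(n,1)$, $n\geq2$, or in $F_4^{-20}$ on a compact quotient $H/\Gamma$ is locally rigid. If $G$ is a simple group not locally isomorphic to $SL(2,\RR)$ and $\Lambda,\Gamma$ are cocompact lattices, then the action of $\Lambda$ on $G/\Gamma$ is locally rigid. Both results are cases of a nonlinear version of Raghunathan's vanishing theorem.

For standard ergodic actions of cocompact rank one lattices by toral automorphisms, we show that, up to finite index, bending along a totally geodesic hypersurface is the only obstruction to rigidity. In particular, some Fuchsian groups have locally rigid Anosov actions on $\TT^4$.

The proofs use a KAM scheme and no commuting elements. Regularity comes from combining the twisted cohomological equations of many elements into one elliptic system.
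\end{abstract}
\maketitle

\section{Introduction}

\subsection{Standard affine actions}
Let $H$ be a connected Lie group with Lie algebra $\fh$, let $\Gamma$ be a cocompact lattice in $H$, and put $M=H/\Gamma$. A diffeomorphism of $M$ is \emph{affine} if it is the composition of a left translation with a map induced by an automorphism of $H$ preserving $\Gamma$. Affine maps preserve the Haar measure. Right invariant vector fields identify $TM$ with $M\times\fh$, and in this frame an affine map has constant derivative. So an affine action $\alpha$ of a group $\Lambda$ has a \emph{linear part} $A:\Lambda\to GL(\fh)$.

Let $G$ be a connected linear semisimple Lie group without compact factors, and let $\Lambda\subset G$. We call $\alpha$ \emph{standard} if
\begin{align}\label{eq:standard}
A(\gamma)=\rho(\gamma)\kappa(\gamma),\qquad \gamma\in\Lambda,
\end{align}
where $\rho$ is a continuous representation of $G$ and $\kappa$ is a bounded representation of $\Lambda$ commuting with $\rho(G)$. The main examples are:
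\begin{itemize}
\item left translations through a homomorphism $G\to H$;
\item actions of arithmetic lattices on tori and nilmanifolds defined by rational representations, where $\kappa$ comes from the compact Galois conjugates;
\item all affine actions of lattices in $Sp(n,1)$, $n\ge2$, and $F_4^{-20}$, by superrigidity (\cite{Corlette}, \cite{GS}; see \cite{FH2} for this formulation).
\end{itemize}
We say that $\alpha$ is \emph{locally rigid} if there is $k$ with the following property. Every $C^\infty$ action that is sufficiently $C^k$ close to $\alpha$ on a compact generating set is conjugate to $\alpha$ by a $C^\infty$ diffeomorphism, which is $C^1$ close to the identity.

\subsection{Motivation and results}
The linearized conjugacy problem for an algebraic action is a system of twisted cohomological equations. Wang \cite{Wang} analyzed these equations over partially hyperbolic homogeneous flows, with a view to proving local rigidity by the KAM method. A single element has infinitely many obstructions. For abelian actions they are removed by a second element commuting with the first.

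Commuting elements also enter the proofs of local rigidity for partially hyperbolic actions of higher rank lattices. One may therefore ask whether higher rank is the real cause of rigidity. The test case is a cocompact lattice in a rank one group, which contains no copy of $\ZZ^2$.

We show that local rigidity does not need higher rank, and does not need property (T) either. Theorem \ref{th:lattice} gives local rigidity under the condition on $\rho$ that appears in Raghunathan's theorem on $\mathrm H^1(\Lambda,\fh)$. It extends the theorem of Fisher and Margulis on affine actions to $Sp(n,1)$ and $F_4^{-20}$, and it applies to many actions of real and complex hyperbolic lattices. Theorem \ref{th:torus} gives a sharp criterion on tori, which even surface groups can satisfy.

\subsection{History and method}
For higher rank abelian groups, local rigidity was proved by Katok and Spatzier \cite{KS} for Anosov actions. Partially hyperbolic actions were treated by Damjanovi\'c and Katok \cite{DK}, Vinhage and Wang \cite{VW}, and Wang \cite{Wang2}. For higher rank lattices, the work of Hurder \cite{Hurder}, Katok and Lewis \cite{KL}, and Margulis and Qian \cite{MQ} led to the theorem of Fisher and Margulis \cite{FM2}. That theorem covers all affine actions when every simple factor of $G$ has real rank at least two.

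In rank one, rigidity theorems were known for isometric actions \cite{FM1}, \cite{Fisher1}, and for boundary actions, which preserve no volume (see \cite{Ghys} and the survey \cite{Fisher2}). For affine actions, Zimmer \cite{Zimmer} used Bochner formulas to prove infinitesimal rigidity with $L^2$ coefficients. Fisher \cite{Fisher1} showed that smooth infinitesimal rigidity together with a tame splitting implies local rigidity. Fisher and Hitchman \cite{FH1}, \cite{FH2} developed harmonic map and Bochner methods for $Sp(n,1)$ and $F_4^{-20}$, with local rigidity of affine actions as one of their goals. We know of no published proof of that statement. We also know of no earlier local rigidity theorem for a volume preserving action with hyperbolicity of a real or complex hyperbolic lattice.

The difficulty is that a Bochner formula only gives an approximate solution of the linearized equation, and only in $L^2$. An $L^2$ solution of a twisted equation for one element is usually not smooth. In \cite{Wang}, smoothness follows only once the solution has a number of derivatives proportional to the twist. From \cite{Wang} we take the idea of estimating derivatives along single expanded directions and then applying elliptic regularity. The new point is that each element is used to control only \emph{some components} of the solution along \emph{some directions}, namely those for which there is no threshold. By Zariski density, this partial information for finitely many conjugates forms an overdetermined elliptic system. The resulting estimate is enough for a KAM iteration of the kind used in \cite{DK}.

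For nonuniform lattices we also need equivariant maps of finite energy with infinite dimensional twisted coefficients. We construct them using Kostant's theorem. On tori we sum Fourier coefficients along rays, as in \cite{DK}. The sum is essentially independent of the ray because the space of suitable rays is connected. This connectedness is what replaces higher rank.

\section{Statement of results}
We write $\fg$ for the Lie algebra of $G$, $K$ for a maximal compact subgroup, $\fg=\mathfrak k\oplus\fp$ for the Cartan decomposition, and $X=G/K$ for the symmetric space, with base point $o$. For a standard action we fix an inner product on $\fh$ for which $\rho(K)$ and $\kappa(\Lambda)$ are orthogonal and $d\rho(\fp)$ is symmetric. The letters $C,c$ denote positive constants depending on the unperturbed action and on any indicated subscripts.

\subsection{Results for semisimple groups and their lattices}
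\begin{definition}
An irreducible finite dimensional complex representation $F$ of a simple real Lie algebra is \emph{exceptional} in the following cases only:
\begin{enumerate}
\item the algebra is $\mathfrak{sl}(2,\RR)$;
\item the algebra is $\mathfrak{so}(n,1)$, $n\geq3$, and $F$ is the space of harmonic polynomials of some degree $j\geq0$ on $\RR^{n,1}$;
\item the algebra is $\mathfrak{su}(n,1)$, $n\geq2$, and $F$ is $\mathrm{Sym}^j\CC^{n+1}$ or its dual, $j\geq0$.
\end{enumerate}
An irreducible representation of $\fg$ is exceptional if it is pulled back from an exceptional representation of a simple factor.
\end{definition}

\begin{theorem}\label{th:lattice}
Let $\Lambda$ be a lattice in $G$. Suppose that $\Lambda$ is cocompact, or that $G$ is simple of real rank one and not locally isomorphic to $SL(2,\RR)$ or $SL(2,\CC)$. Let $\alpha$ be a standard affine action of $\Lambda$ on $M$. If $\rho\otimes\CC$ has no exceptional constituent, then $\alpha$ is locally rigid.
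\end{theorem}

The action need not be ergodic.

\begin{corollary}\label{cor:main}
The following actions are locally rigid:
\begin{enumerate}
\item every affine action on $M$ of every lattice in $Sp(n,1)$, $n\geq2$, or in $F_4^{-20}$;
\item the action of $\Lambda$ on $G/\Gamma$, where $G$ is simple and not locally isomorphic to $SL(2,\RR)$, and $\Lambda$, $\Gamma$ are cocompact lattices in $G$;
\item the action of $G$ on $M$ through a homomorphism $G\to H$, provided that the $G$-module $\fh\otimes\CC$ has no exceptional constituent.
\end{enumerate}
\end{corollary}

Part (2) says that Weil's local rigidity of $\Lambda$ in $G$ persists in the group $\mathrm{Diff}^\infty(G/\Gamma)$. It applies, for example, to the fundamental group of any closed orientable hyperbolic $3$-manifold.

\subsection{Results for toral automorphisms}
Let $M=\TT^d$. Both $\Lambda$ and $G$ act on covectors, through the duals of $A$ and $\rho$. For a frequency $m\in\ZZ^d\setminus0$ and $x=gK$ put $|m|_x=|\rho^*(g)^{-1}m|$. Then $|\gamma m|_{\gamma x}=|m|_x$ for $\gamma\in\Lambda$. Let $X_m$ be the set where $x\mapsto|m|_x$ is minimal. If $\Lambda$ is cocompact, $X_m$ is a nonempty totally geodesic submanifold (Lemma \ref{le:growth}).

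\begin{theorem}\label{th:torus}
Let $G$ be simple of real rank one, let $\Lambda$ be a cocompact lattice, and let $\alpha$ be an ergodic standard action of $\Lambda$ by automorphisms of $\TT^d$.
\begin{enumerate}
\item Suppose that every $X_m$ has codimension at least two. Then, for some $k$, every $C^\infty$ action sufficiently $C^k$ close to $\alpha$ is $C^\infty$ conjugate to an affine action with linear part $A$. If also $\mathrm H^1(\Lambda,\RR^d)=0$, then $\alpha$ is locally rigid.
\item Otherwise $X$ is a real hyperbolic space, and the restriction of $\alpha$ to a subgroup of finite index has a smooth deformation $\alpha_t$ that is not $C^1$ conjugate to an affine action for any $t\neq0$.
\end{enumerate}
\end{theorem}

The hypothesis of (1) passes to subgroups of finite index, and it always holds for $SU(n,1)$, $n\geq2$.

For a second example, let $\mathcal O$ be an order in an indefinite quaternion division algebra over $\mathbb Q$. Its units of norm one form a cocompact lattice $\Lambda\subset SL(2,\RR)$, which acts on $\TT^4=(\mathcal O\otimes\RR)/\mathcal O$ by left multiplication. Here $\rho$ has no zero weight, so each $X_m$ is a point. The central element $-1$ forces $\mathrm H^1(\Lambda,\RR^4)=0$. \emph{So this Anosov action of a Fuchsian group is locally rigid.} Its restriction to any surface subgroup of finite index has only affine perturbations, up to smooth conjugacy.

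\subsection{A criterion for local rigidity}
Theorem \ref{th:lattice} is deduced from the following result. The coboundary operators $\delta_0,\delta_1$ are defined in Section \ref{sec:cochains}.

\begin{theorem}\label{th:criterion}
Let $\Lambda$ be a finitely presented Zariski dense subgroup of $G$, and let $\alpha$ be a standard affine action of $\Lambda$ on $M$. Let $E$ be the space of $L^2$ vector fields on $M$. If $\mathrm H^1(\Lambda,E)=0$ and $\delta_1:E^S\to E^{\mathcal R}$ has closed range, then $\alpha$ is locally rigid.
\end{theorem}

\section{Preliminaries}

\subsection{Cochains}\label{sec:cochains}
Fix a finite presentation $\Lambda=\langle S\mid\mathcal R\rangle$, and let $E$ be a $\Lambda$-module. A cochain $\theta\in E^S$ extends uniquely to the free group on $S$ by the rule $\theta_{ww'}=\theta_w+w\theta_{w'}$. Define
\begin{align*}
(\delta_0u)_s=u-su,\qquad(\delta_1\theta)_r=\theta_r,\qquad s\in S,\ r\in\mathcal R.
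\end{align*}
Then $\mathrm H^1(\Lambda,E)=\ker\delta_1/\operatorname{im}\delta_0$. Suppose $\Lambda$ acts by bounded operators on a Hilbert space $E$, and put
\begin{align*}
\square=\delta_0\delta_0^*+\delta_1^*\delta_1\qquad\text{on }E^S.
\end{align*}
By the Hodge decomposition, $\square$ is invertible exactly when $\mathrm H^1(\Lambda,E)=0$ and $\delta_1$ has closed range.

We regard vector fields on $M$ as maps $M\to\fh$. An affine action acts on them by $(\gamma v)(x)=A(\gamma)v(\alpha(\gamma)^{-1}x)$.

\subsection{Sobolev spaces and diffeomorphisms}
We write $\norm{\cdot}_k$ for the $C^k$ norm and $W^s$ for the $L^2$ Sobolev space of order $s$. We use the usual interpolation inequalities for both scales.

For a vector field $v$ put $\Exp(v)(x)=\exp(v(x))x$. Every diffeomorphism $C^1$ close to the identity equals $\Exp(v)$ for a unique small $v$, and
\begin{align}\label{eq:conj}
\alpha(\gamma)\Exp(v)\alpha(\gamma)^{-1}=\Exp(\gamma v).
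\end{align}
Suppose that $v_1,\dots,v_p$ are $C^1$ small and $\Exp(w)=\Exp(v_1)^{\pm1}\cdots\Exp(v_p)^{\pm1}$. The standard estimates for compositions and inverses (see \cite{Hamilton}) give
\begin{align}\label{eq:comp}
\Big\|w-\sum\pm v_i\Big\|_0\leq C_p\max_i\norm{v_i}_1\cdot\max_i\norm{v_i}_0,\qquad
\norm{w}_k\leq C_{p,k}\max_i\norm{v_i}_k.
\end{align}

\subsection{Representations with first cohomology}
We use the following form of Raghunathan's theorem \cite{Raghunathan}. It can be read off from the classification of Vogan and Zuckerman \cite{VZ}, together with the K\"unneth formula and \cite[Chapter II, \S3]{BW}.

\begin{theorem}\label{th:VZ}
Let $F$ be an irreducible finite dimensional representation of $G$ that is not exceptional, and let $\tau$ be an irreducible unitary representation. Then $\mathrm H^1(\fg,K;\tau\otimes F)=0$. Equivalently, if the Casimir operator acts by the same scalar on $\tau$ and on $F$, then $\Hom_K(\fp,\tau\otimes F)=0$.
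\end{theorem}

\section{The KAM iteration}
We let $\mathcal A$ denote one of two families of affine actions, each with a fixed linear part $A$. Either $\mathcal A=\{\alpha\}$, or $M=\TT^d$ and $\mathcal A$ consists of the actions $x\mapsto A(\gamma)x+\zeta_\gamma$, where $\zeta$ is an $\RR^d$-valued cocycle.

\begin{definition}
The family $\mathcal A$ has \emph{property} (S) if there is an integer $\sigma\geq1$ for which the following holds. Let $\beta\in\mathcal A$, let $\theta$ be a smooth cochain, and let $N\geq1$. Then there are a smooth vector field $v$ and a constant cocycle $\zeta$, with $\zeta=0$ if $\mathcal A=\{\alpha\}$, such that for all $k\geq\sigma$
\begin{gather}
|\zeta|\leq C\norm{\theta}_0,\qquad\norm{v}_k\leq C_kN^{k+\sigma}\norm{\theta}_\sigma,\label{eq:S1}\\
\norm{\theta-\delta_0v-\zeta}_0\leq C_kN^\sigma\big(\norm{\delta_1\theta}_\sigma+N^{-k}\norm{\theta}_k\big).\label{eq:S2}
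\end{gather}
The coboundaries are those of $\beta$, and the constants do not depend on $\beta$.
\end{definition}

\begin{proposition}\label{pr:KAM}
Suppose that $\mathcal A$ has property {\rm(S)} and $\alpha\in\mathcal A$. Then every $C^\infty$ action sufficiently $C^{100\sigma}$ close to $\alpha$ is conjugate to an element of $\mathcal A$ near $\alpha$. The conjugacy is $C^\infty$ and is $C^1$ close to the identity.
\end{proposition}

\begin{proof}
\emph{\textbf{Step I: One conjugation.}} Let $\tilde\alpha(s)=\Exp(\theta_s)\beta(s)$ define an action, with $\beta\in\mathcal A$. Fix $q\geq20\sigma$, $k=5q$ and $B\geq1$. Suppose that $N$ is large and
\begin{align}\label{eq:ind}
\norm{\theta}_0\leq BN^{-q},\qquad\norm{\theta}_k\leq BN^{2k/3}.
\end{align}
In this step the constants may depend on $q$ and $B$. Interpolation gives $\norm{\theta}_j\leq CN^{j-q}$ for $j\leq k$. Both $\tilde\alpha$ and $\beta$ satisfy the relations $\mathcal R$, so \eqref{eq:conj} and \eqref{eq:comp} give $\norm{\delta_1\theta}_0\leq CN^{1-2q}$. Interpolating with $\norm{\delta_1\theta}_k\leq CN^{2k/3}$, we get $\norm{\delta_1\theta}_\sigma\leq CN^{3\sigma-2q}$.

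Take $v$ and $\zeta$ from property (S). Then
\begin{align}\label{eq:v}
\norm{v}_l\leq C_lN^{l+2\sigma-q},\qquad l\geq\sigma.
\end{align}
Put $\beta'(s)=\Exp(\zeta_s)\beta(s)$, so that $\beta'\in\mathcal A$. We have $\Exp(v)^{-1}\tilde\alpha(s)\Exp(v)=\Exp(\theta'_s)\beta'(s)$, where
\begin{align*}
\Exp(\theta'_s)=\Exp(v)^{-1}\Exp(\theta_s)\Exp(sv)\Exp(\zeta_s)^{-1}.
\end{align*}
The linear term of $\theta'$ is $\theta-\delta_0v-\zeta$. By \eqref{eq:comp} and \eqref{eq:S2},
\begin{align}
\norm{\theta'}_0&\leq C\big(N^{6\sigma-2q}+N^{\sigma-k/3}\big)\leq CN^{-3q/2-2\sigma},\label{eq:low}\\
\norm{\theta'}_l&\leq C_l\big(\norm{\theta}_l+N^{l-1}\big),\qquad l\geq\sigma.\label{eq:high}
\end{align}

\emph{\textbf{Step II: Convergence.}} Take $q=20\sigma$, $B=1$ and $N_{n+1}=N_n^{3/2}$, with $N_0$ large. A small enough perturbation satisfies \eqref{eq:ind} with $N=N_0$. By \eqref{eq:low} and \eqref{eq:high}, Step I can be repeated indefinitely. This gives $\theta^n$, $v^n$ and $\beta_n$, with \eqref{eq:ind} valid for $N=N_n$.

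For each $l\geq\sigma$, \eqref{eq:high} and induction on $n$ show that $\norm{\theta^n}_l=O(N_n^{2l/3})$. Suppose that $\norm{\theta^n}_0=O(N_n^{-q})$ for some $q\geq20\sigma$. For large $n$, the estimates of Step I apply with this $q$ to the same $v^n$. Then \eqref{eq:low} gives $\norm{\theta^{n+1}}_0=O(N_{n+1}^{-q-1})$. Hence $\norm{\theta^n}_0=O(N_n^{-q})$ for every $q$, and \eqref{eq:v} gives $\sum_n\norm{v^n}_l<\infty$ for every $l$.

The sum for $l=2$ is small when $N_0$ is large. So $\Exp(v^0)\cdots\Exp(v^n)$ converges in $C^\infty$ to a diffeomorphism that is $C^1$ close to the identity. It conjugates the perturbation to $\lim\beta_n\in\mathcal A$.
\end{proof}

\section{The twisted equations and the proof of Theorem \ref{th:criterion}}
Assume the hypotheses of Theorem \ref{th:criterion}. Write $\fh=\fh_0\oplus\fh_1$, where $\fh_0$ is the space of $\rho(G)$-fixed vectors and $\fh_1$ is its invariant complement. Let $\Delta_0=\sum Z_i^2$, where $\{Z_i\}$ is an orthonormal basis of $\fh_0$. We let $\Delta_0$ act componentwise on $\fh$-valued functions. Since $A(\Lambda)$ is orthogonal on $\fh_0$, the operator $\Delta_0$ commutes with composition by each $\alpha(\gamma)$.

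\subsection{An approximate solution of low regularity}
\begin{lemma}\label{le:L2}
There is $\epsilon\in(0,1)$ such that every smooth cochain $\theta$ can be written as $\theta=\delta_0u+R$, with $u\in W^\epsilon$ and
\begin{align*}
\norm{R}_{W^\epsilon}\leq C\norm{\delta_1\theta}_1,\qquad
\norm{\Delta_0^ju}_{L^2}\leq C_j\norm{\theta}_{2j}\quad(j\geq0).
\end{align*}
\end{lemma}

\begin{proof}
The operators $\delta_i$ and $\delta_i^*$ are built from constant matrices and compositions with maps $\alpha(\gamma)$. So they are bounded on every $W^s$ and commute with $\Delta_0$. The operator $\square$ is positive and invertible on $L^2$, so $\norm{1-c\square}_{L^2}<1$ for small $c$. By interpolation with $W^1$, the same inequality holds on $W^\epsilon$ for small $\epsilon$. Thus $\square^{-1}=c\sum_n(1-c\square)^n$ is bounded on $W^\epsilon$.

Put $u=\delta_0^*\square^{-1}\theta$. Then $R=\square^{-1}\delta_1^*\delta_1\theta$. Applying $\Delta_0^j$ to the partial sums of the series shows that $\Delta_0^ju=\delta_0^*\square^{-1}\Delta_0^j\theta$. The estimates follow.
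\end{proof}

\subsection{The twisted equation for one element}
Call a pair $(Y,\ell)\in\fh\times\fh^*$ \emph{adapted} to $a\in\Lambda$ if, as $n\to+\infty$, the norm $|A(a)^{-n}Y|$ decays exponentially and $|\ell\circ A(a)^n|$ grows subexponentially.

\begin{lemma}\label{le:twisted}
Let $(Y,\ell)$ be adapted to $a$, and let $k\geq1$. Suppose that
\begin{align*}
u-au=\varphi-\psi,\qquad u,\psi\in W^\epsilon,\quad\varphi\in W^k.
\end{align*}
Then $Y^k\ell(u)=p+p'$, with $\norm{p}_{L^2}\leq C_k\norm{\varphi}_{W^k}$ and $\norm{p'}_{W^{-k}}\leq C_k\norm{\psi}_{W^\epsilon}$.
\end{lemma}

\begin{proof}
Write $A=A(a)$ and $T_nw=Y^k\ell(a^nw)$. For every $j$,
\begin{align*}
Y^j\ell(a^nw)=\big((A^{-n}Y)^j\,\ell(A^nw)\big)\circ\alpha(a)^{-n}.
\end{align*}
Since $\alpha(a)$ preserves volume, there is $b>0$ such that for every $\eta>0$
\begin{align}\label{eq:decay}
\norm{Y^j\ell(a^nw)}_{L^2}\leq C_{j,\eta}\,e^{(\eta-jb)n}\norm{w}_{W^j}.
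\end{align}
The case $j=k$ shows that $p=\sum_{n\geq0}T_n\varphi$ converges in $L^2$, with the required bound.

The operators $Y^k$ and $Y^{k-1}$ are bounded from $L^2$ to $W^{-k}$. So the cases $j=0,1$ of \eqref{eq:decay} bound $T_n$ as a map from $L^2$, and from $W^1$, into $W^{-k}$. Interpolating,
\begin{align*}
\norm{T_nw}_{W^{-k}}\leq C_{k,\eta}\,e^{(\eta-\epsilon b)n}\norm{w}_{W^\epsilon}.
\end{align*}
Choose $\eta<\epsilon b$. Then $p'=-\sum_{n\geq0}T_n\psi$ converges in $W^{-k}$ with the required bound, and $T_nu\to0$. Now apply $Y^k\ell$ to the identity $u=\sum_{i<n}a^i(\varphi-\psi)+a^nu$ and let $n\to\infty$.
\end{proof}

\subsection{An elliptic system}
\begin{lemma}\label{le:elliptic}
There are finitely many pairs $(Y_i,\ell_i)$, each adapted to some $a_i\in\Lambda$, with the following property. If $0\neq\xi\in\fh^*$ vanishes on $\fh_0$ and $0\neq w\in\fh$, then $\xi(Y_i)\ell_i(w)\neq0$ for some $i$.
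\end{lemma}

\begin{proof}
Since $\Lambda$ is Zariski dense, it contains an element $a$ whose hyperbolic part is regular \cite{BL}. Let $E^+\subset\fh$ be the sum of the generalized eigenspaces of $\rho(a)$ for the eigenvalues of modulus $>1$. Let $E^\leq\subset\fh^*$ be the corresponding sum for the transpose of $\rho(a)$ and the eigenvalues of modulus $\leq1$.

In any representation of $G$, the element $a$ has determinant one. It has an eigenvalue of modulus $>1$ unless the representation is trivial. Applying these facts to quotient modules, we see that the $G$-translates of $E^+$ span $\fh_1$ and the $G$-translates of $E^\leq$ span $\fh^*$.

Given $\xi$ and $w$, we can therefore choose $Y\in E^+$ and $\ell\in E^\leq$ so that neither $g\mapsto\xi(\rho(g)Y)$ nor $g\mapsto\ell(\rho(g)^{-1}w)$ vanishes identically. As $G$ is connected, their product is a nonzero matrix coefficient. By Zariski density it is nonzero at some $\gamma\in\Lambda$. By \eqref{eq:standard}, the pair $(\rho(\gamma)Y,\ell\circ\rho(\gamma)^{-1})$ is adapted to $\gamma a\gamma^{-1}$. Compactness of the set of unit pairs $(\xi,w)$ gives a finite family.
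\end{proof}

\subsection{Proof of Theorem \ref{th:criterion}}
By Proposition \ref{pr:KAM}, it is enough to check property (S) for $\{\alpha\}$. Given $\theta$, take $u$ and $R$ from Lemma \ref{le:L2}. For even $k\geq\dim M$ consider the differential operator
\begin{align*}
\mathcal Du=\Big(\Delta_0^{k/2}u,\ \big(Y_i^k\ell_i(u)\big)_i\Big).
\end{align*}
Its principal symbol is injective at every $\xi\neq0$. If $\xi|_{\fh_0}\neq0$ this follows from the first component, and otherwise it is Lemma \ref{le:elliptic}. Hence $1=\mathcal Q\mathcal D+\mathcal K$, where $\mathcal Q$ is a pseudodifferential operator of order $-k$ and $\mathcal K$ is smoothing.

Write each $a_i$ as a fixed word in $S$. Then $u-a_iu=\theta_{a_i}-R_{a_i}$. By Lemmas \ref{le:L2} and \ref{le:twisted}, $\mathcal Du$ is the sum of a term of size $C_k\norm{\theta}_k$ in $L^2$ and a term of size $C_k\norm{\delta_1\theta}_1$ in $W^{-k}$. Therefore
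\begin{align}\label{eq:split}
u=u'+u'',\qquad\norm{u'}_{W^k}\leq C_k\norm{\theta}_k,\qquad\norm{u''}_{L^2}\leq C_k\norm{\delta_1\theta}_1.
\end{align}

Let $v$ be the projection of $u$ to the eigenfunctions of a fixed Laplacian on $M$ with eigenvalues at most $N^2$. Note that $v$ does not depend on $k$. Since $\norm{u}_{L^2}\leq C\norm{\theta}_0$, Sobolev embedding gives \eqref{eq:S1} for $\sigma\geq\dim M$.

Put $w=\theta-\delta_0v=R+\delta_0(u-v)$. By \eqref{eq:split},
\begin{align*}
\norm{w}_{L^2}+N^{-k}\norm{w}_{W^k}\leq C_k\big(\norm{\delta_1\theta}_1+N^{-k}\norm{\theta}_k\big).
\end{align*}
By Sobolev embedding and interpolation, $\norm{w}_0$ is at most $C_kN^{\dim M}$ times the left side. For odd $k$ we use the estimate for $k-1$. This proves \eqref{eq:S2} with $\sigma=\dim M+1$. \qed

\section{Proof of Theorem \ref{th:lattice} and Corollary \ref{cor:main}}
Let $\Lambda$ be a lattice as in Theorem \ref{th:lattice}. Let $(\pi,\cH)$ be a separable unitary representation of $\Lambda$, and let $F$ be an irreducible finite dimensional complex representation of $G$, which we also denote by $\rho$. Give $F$ a $K$-invariant norm for which $\fp$ is Hermitian. On the $\Lambda$-module $\cH\otimes F$ define the norms $|v|_{gK}=|\rho(g)^{-1}v|$.

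Given a cocycle $z:\Lambda\to\cH\otimes F$, call a smooth map $f:X\to\cH\otimes F$ \emph{equivariant} if $f(\gamma x)=\gamma f(x)+z_\gamma$. The function $|df(x)|_x$ is then $\Lambda$-invariant.

\subsection{Equivariant maps of finite energy}
\begin{lemma}\label{le:energy}
If $\Lambda$ is neat, then every cocycle has an equivariant map $f$ with $\int_{\Lambda\backslash X}|df|^2<\infty$.
\end{lemma}

\begin{proof}
Equivariant maps exist, and they can be patched by partitions of unity on $\Lambda\backslash X$. This settles the cocompact case. In rank one it remains to treat finitely many cusps \cite{GR}.

A cusp has the form $\Lambda_U\backslash\{na_tK:n\in U,\ t\geq0\}$, after a choice of base point. Here $U$ is a maximal unipotent subgroup, $\Lambda_U=\Lambda\cap U$ is cocompact in $U$, and $a_t=\exp tT$. We have $\fu=\fu_1\oplus\fu_2$, with $\operatorname{ad}T=j$ on $\fu_j$. The volume element is $e^{-Qt}dn\,dt$, where $Q=\dim\fu_1+2\dim\fu_2$. Our assumption on $G$ gives $Q>2$. So it is enough to find a $\Lambda_U$-equivariant map with $|df|\leq Ce^t$ for $t\geq0$.

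\smallskip
\emph{\textbf{Step I: Differential equations for $F$.}} Let $\mu$ be the largest eigenvalue of $T$ on $F$, and let $\mathrm{pr}:F\to F_\mu$ be the corresponding eigenprojection. For $v\in F$ put $p_v(n)=\mathrm{pr}\,\rho(n)^{-1}v$. Let $\mathcal U$ be the enveloping algebra of $\fu\otimes\CC$, graded by $T$. We view elements of $\mathcal U\otimes F_\mu^*$ as left invariant differential operators from $F_\mu$-valued functions on $U$ to scalar functions.

Since $F$ is irreducible, the natural map $\mathcal U\otimes F_\mu^*\to F^*$ is onto and $F^*/\fu F^*=F^*_\mu$. In particular $v\mapsto p_v$ is injective. The kernel $I$ of the natural map consists of the operators that annihilate every $p_v$. It is a graded left submodule, and it is generated by homogeneous elements $D_1,\dots,D_r$ whose degrees are those occurring in $I/\fu I\cong\mathrm H_1(\fu,F^*)$.

By Kostant's theorem \cite{Kostant} these degrees are $\langle\varpi,\beta^\vee\rangle+1$. Here $\varpi$ is the highest weight of $F$, and $\beta$ runs over the simple roots of $\fg\otimes\CC$ with $\beta(T)=1$. For such $\beta$, the fundamental weight $\varpi_\beta$ takes the value $1$ at $T$ for $\mathfrak{so}(n,1)$, $n\geq4$, and for $\mathfrak{su}(n,1)$, $n\geq2$. It takes the value $2$ in the quaternionic and octonionic cases. Thus $\mu=\varpi(T)\geq\langle\varpi,\beta^\vee\rangle$, and
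\begin{align}\label{eq:degree}
\deg D_i\leq\mu+1.
\end{align}

Suppose that $\psi\in C_c^\infty(U,F_\mu^*)$ satisfies $\int\langle\psi,p_v\rangle=0$ for all $v$. We claim that there are $\psi_i\in C_c^\infty(U)$ such that
\begin{align}\label{eq:factor}
\int_U\langle\psi,\varphi\rangle=\sum_i\int_U\psi_i\,D_i\varphi\qquad\text{for all smooth }\varphi.
\end{align}
Make $C_c^\infty(U)$ a right $\mathcal U$-module by transposition. Tensor products are right exact, so the claim says that $\psi$ has zero image in $C_c^\infty(U)\otimes_{\mathcal U}F^*$. Send $\chi\otimes\ell$ to the function $n\mapsto\chi(n)\rho^*(n)\ell$. This identifies the tensor product with $C_c^\infty(U,F^*)$ modulo derivatives along $\fu$. Integration identifies this quotient with $F^*$, because $U$ is connected and unimodular. The image of $\psi$ is the functional $v\mapsto\int\langle\psi,p_v\rangle$, which is zero. This proves the claim.

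\smallskip
\emph{\textbf{Step II: Extension into the cusp.}} Choose a smooth $\Lambda_U$-equivariant map $f_0:U\to\cH\otimes F$, and put
\begin{align*}
\varphi(na_t)=\mathrm{pr}\,\rho(na_t)^{-1}f_0(n)=e^{-\mu t}\varphi(n).
\end{align*}
For $\gamma\in\Lambda_U$, the difference $\varphi(\gamma n)-\pi(\gamma)\varphi(n)$ has the form $p_v(n)$ with $v\in\cH\otimes F$. So each $|D_i\varphi|$ is $\Lambda_U$-invariant on $U$, and hence bounded there.

Choose $\Psi\in C_c^\infty(U,\Hom(F_\mu,F))$ with $\int\Psi p_v=v$ for all $v\in F$. For $g=na_t$ define
\begin{align*}
f(gK)=\rho(g)\int_U\Psi(n')\varphi(gn')\,dn'.
\end{align*}
The linear map $f_0\mapsto f$ preserves constant functions and commutes with the linear action of $\Lambda_U$. Thus $f$ is equivariant.

Let $Z\in\fu\oplus\RR T$, regarded as a left invariant vector field. A change of variables moves the derivative onto the kernel:
\begin{align*}
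\rho(g)^{-1}Zf(gK)=\int_U\Psi_Z(n')\varphi(gn')\,dn'.
\end{align*}
Here $\Psi_Z$ is smooth, compactly supported and independent of $g$ and $f_0$. It annihilates every $p_v$, since constants are preserved. Now $\varphi(gn')=e^{-\mu t}\varphi(n\,a_tn'a_t^{-1})$, and applying $D_i$ in the variable $n'$ produces a factor $e^{t\deg D_i}$. By \eqref{eq:factor} and \eqref{eq:degree}, we get $|df|\leq Ce^t$.
\end{proof}

\subsection{Vanishing with unitary coefficients}
The next argument is the classical one of \cite{Raghunathan}, \cite{BW} and \cite{Zimmer}, applied with Lemma \ref{le:energy}.

\begin{lemma}\label{le:reduced}
If $F$ is not exceptional, then every cocycle $z:\Lambda\to\cH\otimes F$ is a pointwise limit of coboundaries.
\end{lemma}

\begin{proof}
The assertion is that the affine action defined by $z$ has almost fixed points. This property passes from a subgroup of finite index to $\Lambda$, by averaging over coset representatives. So we may assume that $\Lambda$ is neat.

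Take $f$ from Lemma \ref{le:energy}. Then $df$ is a closed $L^2$ form on $\Lambda\backslash X$, with values in the flat bundle defined by $\cH\otimes F$. Let $\omega$ be its component orthogonal to all differentials of compactly supported smooth sections. The form $\omega$ is closed and coclosed.

The space of $L^2$ one-forms is $\Hom_K(\fp,\Pi\otimes F)$, where $\Pi$ is the unitary representation of $G$ induced from $\pi$. By Kuga's lemma \cite[Chapter II, \S2]{BW}, the Hodge Laplacian is the difference of the Casimir operators of $F$ and $\Pi$. Decompose $\Pi$ as a direct integral of irreducible representations. By Theorem \ref{th:VZ}, almost every component of $\omega$ vanishes. Thus $\omega=0$.

It follows that $df=\lim d\phi_j$ in $L^2$, where $\phi_j(\gamma x)=\gamma\phi_j(x)$. By the Poincar\'e inequality on balls of $X$, there are vectors $v_j$ with $f-\phi_j-v_j\to0$ in $L^2_{\mathrm{loc}}$. Hence $z_\gamma=\lim(v_j-\gamma v_j)$.
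\end{proof}

\subsection{Proof of Theorem \ref{th:lattice}}
Lattices are finitely presented and Zariski dense. By Theorem \ref{th:criterion}, it suffices to show that $\square$ is invertible for $E=L^2(M,\fh\otimes\CC)$. We use an ultrapower, as is customary in the study of property (T).

By \eqref{eq:standard}, $E$ is a finite sum of modules $\cH_F\otimes F$, where $F$ is not exceptional and $\cH_F=L^2(M)\otimes\Hom_G(F,\fh\otimes\CC)$ is unitary. If $\square$ is not invertible, there are unit cochains $\theta^j$ with $\delta_1\theta^j\to0$ and $\delta_0^*\theta^j\to0$. In a Hilbert ultrapower of $E$ they define a nonzero cocycle orthogonal to all coboundaries. The ultrapower is again a sum of unitary representations tensored with the same $F$, and the cocycle takes values in a separable submodule of this form. This contradicts Lemma \ref{le:reduced}. \qed

\subsection{Proof of Corollary \ref{cor:main}}
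In (1), every affine action is standard and there are no exceptional representations. In (2), $\rho$ is the adjoint representation, which has an exceptional constituent only for $\mathfrak{sl}(2,\RR)$.

For (3), choose a cocompact lattice $\Lambda\subset G$, and let $\tilde\alpha$ be a small perturbation of $\alpha$. By Theorem \ref{th:lattice}, after a $C^1$ small conjugation we have $\tilde\alpha=\alpha$ on $\Lambda$. The map $\Phi(g)=\tilde\alpha(g)\alpha(g)^{-1}$ then factors through the compact space $G/\Lambda$. So $\Phi(g)=\Exp(w_g)$, with $\norm{w_g}_1$ uniformly small on all of $G$.

By \eqref{eq:conj}, $w_{\gamma g}=\gamma w_g$ for $\gamma\in S^{\pm1}$, and hence for all $\gamma\in\Lambda$. It follows that, for each $x$, the vector $w_g(x)\in\fh$ and the derivative $Dw_g(x)\in\Hom(\fh,\fh)$ have bounded $\Lambda$-orbits. Their $G$-orbits are then bounded too, so they are fixed by $G$. Thus $w_g$ takes values in $\fh_0$, and its derivative vanishes on $\fh_1$. Since $\fh_1$ contains the image of $\fg$, the map $\Phi(g)$ commutes with $\alpha(G)$. Therefore $\Phi$ is a homomorphism. Its kernel is a closed normal subgroup containing $\Lambda$, so it is all of $G$. \qed

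\section{Proof of Theorem \ref{th:torus}}
Assume the hypotheses of Theorem \ref{th:torus}, and write $|m|=|m|_o$.

\subsection{Growth of frequencies}
The first part of the next lemma is standard in the theory of minimal vectors \cite{RS}. The quantitative part plays the role that Katznelson's lemma has in \cite{DK}.

\begin{lemma}\label{le:growth}
Each $X_m$ is a nonempty, proper, complete totally geodesic submanifold of $X$. The function $|m|_x$ increases along the normal rays leaving $X_m$. There are constants $b,c,C>0$, independent of $m$, such that
\begin{align}\label{eq:growth}
|m|_x\geq c\,|m|^{-C}e^{b\dist(x,X_m)},\qquad x\in X.
\end{align}
\end{lemma}

\begin{proof}
The minimum is attained because $\Lambda$ is cocompact and $\Lambda m\subset\ZZ^d$. Let $y\in X_m$, and let $\fp_y\subset\fg$ be the space of infinitesimal transvections at $y$. For a unit vector $Z\in\fp_y$, decompose $m=\sum m_j$ into eigenvectors of $Z$ with eigenvalues $j$. Then
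\begin{align}\label{eq:convex}
|m|^2_{\exp(tZ)y}=\sum_je^{-2jt}|m_j|_y^2,\qquad\sum_jj\,|m_j|_y^2=0.
\end{align}
This function of $t$ is constant if $Zm=0$, and strictly convex otherwise. So $X_m$ is convex and equals $\exp(\fp_y\cap\fg_m)y$, where $\fg_m$ is the annihilator of $m$. If $X_m=X$, then $\Lambda m$ is finite, which contradicts ergodicity. This proves the first two assertions.

In rank one, all unit transvections have the same eigenvalues. The second identity in \eqref{eq:convex} therefore gives $\sum_{j<0}|m_j|_y^2\geq c|Zm|_y^2$. Hence
\begin{align*}
|m|_{\exp(tZ)y}\geq c\,e^{bt}|Zm|_y,\qquad t\geq0.
\end{align*}
Since $|m|_y\leq|m|$, it remains to prove that $|Zm|_y\geq c|m|_y^{-C}$ when $Z$ is normal to $X_m$.

For $W\in\fg$, let $W^*$ be its adjoint at $y$. Then $[W,W^*]\in\fp_y$, so \eqref{eq:convex} gives $|W^*m|_y=|Wm|_y$. Thus $\fg_m$ is stable under adjoints, and a normal vector $Z$ is orthogonal to all of $\fg_m$. After applying an element of $\Lambda$, we may assume that $y$ lies in a fixed compact set. It is then enough to show that the nonzero singular values of the map $\fg\to\RR^d$, $W\mapsto Wm$, are at least $c|m|^{-C}$.

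The Zariski closure of $A(\Lambda)$ is defined over $\mathbb Q$. Its Lie algebra $\mathfrak l$ lies in $d\rho(\fg)\oplus\mathfrak c$, with $\mathfrak c$ compact, and it projects onto $d\rho(\fg)$ by Borel density. Since $\fg$ is simple and noncompact, $d\rho(\fg)$ is a simple ideal of $\mathfrak l$. It therefore has a basis of matrices whose entries are real algebraic integers.

In this basis, the minors of the map $W\mapsto Wm$ are integers of a fixed number field, all of whose conjugates are $O(|m|^C)$. Taking norms shows that every nonzero minor is at least $c|m|^{-C}$ in absolute value. The bound for the singular values follows.
\end{proof}

\subsection{Proof of (1)}
We check property (S) for the family of actions $x\mapsto A(\gamma)x+\zeta_\gamma$. The translation parts multiply Fourier coefficients by numbers of modulus one, so all the estimates below are uniform in this family.

Let $\theta$ be a smooth cochain. Let $P$ be a path in the Cayley graph that starts at $\gamma$ and is labelled by a word $w$. Denote by $I_m(P)$ the $m$-th Fourier coefficient of $\gamma\theta_w$. It is additive in $P$. If $P$ has bounded length, then
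\begin{align}\label{eq:edge}
|I_m(P)|\leq C_k\,e^{C\dist(o,\gamma o)}\,|m|_{\gamma o}^{-k}\,\norm{\theta}_k.
\end{align}
If $P$ is also closed, then \eqref{eq:edge} holds with $\delta_1\theta$ in place of $\theta$. Indeed, $w$ is then one of finitely many products of conjugates of relators.

Since $\Lambda$ is hyperbolic, a word of length $L$ that is trivial in $\Lambda$ is a product of $O(L)$ conjugates of relators by words of length $O(L)$. So for a loop $P$ of length $L$ through the identity,
\begin{align}\label{eq:loop}
|I_m(P)|\leq Ce^{CL}\norm{\delta_1\theta}_0.
\end{align}

\smallskip
\emph{\textbf{Step I: Summation along rays.}} For each $m\neq0$, choose a normal ray leaving $X_m$ and passing through $o$. Let $P_m$ be an edge path from the identity that follows the part of this ray beyond $o$. We require it to stay at uniformly bounded distance from the ray, with boundedly many edges per unit of length. Define $\hat u(0)=0$ and $\hat u(m)=I_m(P_m)$.

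By Lemma \ref{le:growth}, at distance $t$ beyond $o$ on the ray we have both $|m|_x\geq|m|$ and $|m|_x\geq c|m|^{-C}e^{bt}$. In \eqref{eq:edge}, apply the second bound to a fixed large number of the $k$ factors, and the first bound to the rest. The series for $\hat u(m)$ then converges, and for a fixed $\sigma_1$,
\begin{align}\label{eq:tame}
|\hat u(m)|\leq C_k|m|^{\sigma_1-k}\norm{\theta}_k,\qquad k\geq\sigma_1.
\end{align}
So $u$ is a smooth, possibly complex, vector field.

\smallskip
\emph{\textbf{Step II: Comparison of two rays.}} Let $\bar\theta$ be the mean of $\theta$, and put $R=\theta-\bar\theta-\delta_0u$. We claim that, after increasing $\sigma_1$,
\begin{align}\label{eq:rem}
|\hat R(m)|\leq C|m|^{\sigma_1}\norm{\delta_1\theta}_{\sigma_1}.
\end{align}
For $s\in S$ and $m\neq0$ we have
\begin{align*}
\hat R_s(m)=I_m([e,s])+I_m(sP_{s^{-1}m})-I_m(P_m).
\end{align*}
The two infinite paths follow normal rays leaving $X_m$, through $so$ and $o$ respectively. The nearest point projection to $X_m$ is $1$-Lipschitz, so the feet of these rays are a bounded distance apart. By \eqref{eq:growth}, they lie within $C\log(2+|m|)$ of $o$. Extend both edge paths backwards to the feet.

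Here we use the hypothesis: since $X_m$ has codimension at least two, its unit normal spheres are connected. So the initial vectors of the two rays are joined by a path $Z_\tau$, $0\leq\tau\leq1$, of bounded speed in the unit normal bundle. Put $\Sigma(\tau,t)=\exp(tZ_\tau)$, using the Riemannian exponential map. Bounded curvature and \eqref{eq:growth} give
\begin{gather*}
|\partial_\tau\Sigma|\leq Ce^{Ct},\qquad\dist(o,\Sigma(\tau,t))\leq t+C\log(2+|m|),\\
|m|_{\Sigma(\tau,t)}\geq c|m|^{-C}e^{bt}.
\end{gather*}

For each integer $t\geq0$, divide the curve $\Sigma(\cdot,t)$ into $J^t$ equal parameter intervals, where $J$ is a fixed large integer. Approximating the division points by points of $\Lambda o$ gives an edge path $Q_t$ of length $O(J^t)$ between the two extended paths. The loop bounding the strip between $Q_t$ and $Q_{t+1}$ splits into $J^t$ loops of bounded length. By \eqref{eq:edge} for closed paths, these contribute at most
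\begin{align*}
C_k\,J^t\,e^{Ct}|m|^C\big(|m|^Ce^{-bt}\big)^k\norm{\delta_1\theta}_k.
\end{align*}
For a fixed large $k$ this is summable in $t$. The same bound with $\theta$ in place of $\delta_1\theta$ shows that $I_m(Q_t)\to0$.

What is left is the loop formed by $[e,s]$, the two backward extensions, and $Q_0$. It has length $O(\log(2+|m|))$, so \eqref{eq:loop} bounds its contribution by $C|m|^C\norm{\delta_1\theta}_0$. This proves \eqref{eq:rem}.

\smallskip
\emph{\textbf{Step III: Truncation.}} Let $v$ be the real part of the truncation of $u$ to $|m|\leq N$. Let $\zeta$ be the orthogonal projection of $\bar\theta$ to the finite dimensional space of constant cocycles. Then $|\bar\theta-\zeta|\leq C\norm{\delta_1\theta}_0$, and \eqref{eq:S1} follows from \eqref{eq:tame}.

The cochain $\theta-\delta_0v-\zeta$ is the real part of $R+\delta_0(u-v)+\bar\theta-\zeta$. Estimate $\hat R(m)$ by \eqref{eq:rem} for $|m|\leq N$. Estimate the tails of $R$ and $u$ by \eqref{eq:tame}. This gives \eqref{eq:S2} with $\sigma=\sigma_1+d+1$.

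By Proposition \ref{pr:KAM}, a small perturbation is smoothly conjugate to an action $x\mapsto A(\gamma)x+\zeta_\gamma$ with $\zeta$ small. If $\mathrm H^1(\Lambda,\RR^d)=0$, conjugation by a small translation removes $\zeta$. \qed

\subsection{Proof of (2)}
We use the covering argument of Millson \cite{Millson} and the bending construction of Johnson and Millson \cite{JM}, now with values in a diffeomorphism group.

By Lemma \ref{le:growth}, some $X_m$ is a hypersurface. Among rank one symmetric spaces, only the real hyperbolic spaces contain totally geodesic hypersurfaces. As $|m|_x$ is constant on $X_m$, the frequencies $\gamma^{-1}m$ with $\gamma o$ within a given distance of $X_m$ form a finite set. So the stabilizer $\Lambda_m$ of $m$ acts cocompactly on $X_m$.

Let $\Lambda'$ be a torsion free normal subgroup of finite index that acts trivially on $(\ZZ/q\ZZ)^d$, with $q$ large. Suppose that $\gamma\in\Lambda'$ and $\gamma X_m$ meets $X_m$. After conjugating by $\Lambda_m$, we may assume that they meet in a fixed compact set. Then $\gamma m$ is bounded independently of $q$ and is congruent to $m$, so $\gamma m=m$. Thus $X_m$ projects to a closed embedded hypersurface in $\Lambda'\backslash X$, whose fundamental group is the stabilizer of $m$. Passing to a double cover if necessary, we make it two-sided.

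Suppose that the hypersurface separates. The fundamental group of each side contains an element that moves $m$. Pass to a congruence cover at a level that detects both of these elements. Every vertex of the graph dual to the preimage of the hypersurface then has degree at least two. This finite graph contains a cycle, so some component of the preimage does not separate.

Replacing $m$ by a translate, we obtain a subgroup of finite index that is an HNN extension
\begin{align*}
\Lambda''=\langle\Lambda_0,\ \gamma_0\mid\gamma_0\gamma\gamma_0^{-1}=\iota(\gamma),\ \gamma\in\Lambda_1\rangle,
\end{align*}
where $\Lambda_1$ fixes $m$.

Let $w\in\RR^d$ be the vector dual to $m$ for the inner product at a point $y\in X_m$. Transvections along $X_m$ are symmetric and fix $m$, so $w$ does not depend on $y$. Hence $w$ is fixed by $\Lambda_m$, and $\langle m,w\rangle>0$. The flow $\psi_t$ of the vector field $\sin(2\pi\langle m,x\rangle)\,w$ commutes with $\alpha(\Lambda_1)$. Therefore
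\begin{align*}
\alpha_t|_{\Lambda_0}=\alpha|_{\Lambda_0},\qquad\alpha_t(\gamma_0)=\alpha(\gamma_0)\psi_t
\end{align*}
defines a smooth family of actions of $\Lambda''$. The map $\alpha_t(\gamma_0)$ fixes the origin, and its Jacobian there has absolute value $e^{2\pi t\langle m,w\rangle}$. This is different from $1$ when $t\neq0$, so $\alpha_t(\gamma_0)$ is not $C^1$ conjugate to an affine map. \qed

\begin{thebibliography}{99}
\bibitem{BL} Y. Benoist and F. Labourie, Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable et instable diff\'erentiables, Invent. Math. 111 (1993).
\bibitem{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.
\bibitem{Corlette} K. Corlette, Archimedean superrigidity and hyperbolic geometry, Ann. of Math. 135 (1992).
\bibitem{DK} D. Damjanovi\'c and A. Katok, Local rigidity of partially hyperbolic actions I. KAM method and $\ZZ^k$ actions on the torus, Ann. of Math. 172 (2010).
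\bibitem{Fisher1} D. Fisher, First cohomology and local rigidity of group actions, preprint, 2005.
\bibitem{Fisher2} D. Fisher, Local rigidity of group actions: past, present, future, MSRI Publ. 54 (2007).
\bibitem{FH1} D. Fisher and T. Hitchman, Cocycle superrigidity and harmonic maps with infinite-dimensional targets, Int. Math. Res. Not. (2006).
\bibitem{FH2} D. Fisher and T. Hitchman, Strengthening Kazhdan's property (T) by Bochner methods, Geom. Dedicata 160 (2012).
\bibitem{FM1} D. Fisher and G. Margulis, Almost isometric actions, property (T), and local rigidity, Invent. Math. 162 (2005).
\bibitem{FM2} D. Fisher and G. Margulis, Local rigidity of affine actions of higher rank groups and lattices, Ann. of Math. 170 (2009).
\bibitem{GR} H. Garland and M. S. Raghunathan, Fundamental domains for lattices in ($\RR$-)rank 1 semisimple Lie groups, Ann. of Math. 92 (1970).
\bibitem{Ghys} \'E. Ghys, Rigidit\'e diff\'erentiable des groupes fuchsiens, Publ. Math. IH\'ES 78 (1993).
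\bibitem{GS} M. Gromov and R. Schoen, Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one, Publ. Math. IH\'ES 76 (1992).
\bibitem{Hamilton} R. Hamilton, The inverse function theorem of Nash and Moser, Bull. Amer. Math. Soc. 7 (1982).
\bibitem{Hurder} S. Hurder, Rigidity for Anosov actions of higher rank lattices, Ann. of Math. 135 (1992).
\bibitem{JM} D. Johnson and J. Millson, Deformation spaces associated to compact hyperbolic manifolds, Progr. Math. 67, Birkh\"auser, 1987.
\bibitem{KL} A. Katok and J. Lewis, Local rigidity for certain groups of toral automorphisms, Israel J. Math. 75 (1991).
\bibitem{KS} A. Katok and R. Spatzier, Differential rigidity of Anosov actions of higher rank abelian groups and algebraic lattice actions, Proc. Steklov Inst. Math. 216 (1997).
\bibitem{Kostant} B. Kostant, Lie algebra cohomology and the generalized Borel--Weil theorem, Ann. of Math. 74 (1961).
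\bibitem{MQ} G. Margulis and N. Qian, Rigidity of weakly hyperbolic actions of higher real rank semisimple Lie groups and their lattices, Ergodic Theory Dynam. Systems 21 (2001).
\bibitem{Millson} J. Millson, On the first Betti number of a constant negatively curved manifold, Ann. of Math. 104 (1976).
\bibitem{Raghunathan} M. S. Raghunathan, On the first cohomology of discrete subgroups of semisimple Lie groups, Amer. J. Math. 87 (1965).
\bibitem{RS} R. Richardson and P. Slodowy, Minimum vectors for real reductive algebraic groups, J. London Math. Soc. 42 (1990).
\bibitem{VW} K. Vinhage and Z. J. Wang, Local rigidity of higher rank homogeneous abelian actions: a complete solution via the geometric method, arXiv:1510.00848.
\bibitem{VZ} D. Vogan and G. Zuckerman, Unitary representations with non-zero cohomology, Compositio Math. 53 (1984).
\bibitem{Wang} Z. J. Wang, The twisted cohomological equation over the partially hyperbolic flow, arXiv:1809.04672.
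\bibitem{Wang2} Z. J. Wang, Local rigidity of higher rank partially hyperbolic algebraic actions, arXiv:1103.3077.
\bibitem{Zimmer} R. Zimmer, Infinitesimal rigidity for smooth actions of discrete subgroups of Lie groups, J. Differential Geom. 31 (1990).
\end{thebibliography}
\end{document}
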